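\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar{\partial}}
\newcommand{\zb}{\bar{z}}
\newcommand{\la}{\lambda}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\koniec}{\begin{flushright}$\Box$\end{flushright}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Isometric Minimal Surfaces in Spheres, Hitchin Equations and the Toda Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if two minimal immersions of a closed surface into round spheres of arbitrary dimensions induce the same metric, then each is a sum of linear images of finitely many members of the associated family of the other. This is the spherical counterpart of Calabi's classification of isometric minimal surfaces in Euclidean space. We also obtain a normal form for the moduli space.

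The proof treats the immersions as solutions to the Hitchin equations with nilpotent Higgs fields of rank one. A rotationally symmetric solution of Painlev\'e type shows that the theorem fails for non--compact surfaces.
\end{abstract}

\section{Introduction}
Let $M$ be a closed, connected, oriented surface with a Riemannian metric, written as $2V dz\,d\zb$ in an isothermal coordinate. A map $f:M\to\R^n$ is an isometric minimal immersion into the unit sphere $S^{n-1}$ if and only if
\be\label{minimal}
f_{z\zb}+Vf=0,\qquad f\cdot f=1,\qquad f_z\cdot f_z=0.
\ee
Two such maps are congruent if they differ by a linear isometry between the spans of their images, or equivalently if they have the same kernel $f(x)\cdot f(y)$. A direct sum $a_1f_1\oplus\dots\oplus a_mf_m$ with $\sum a_j^2=1$ is again a solution. The moduli space of all solutions, with $n$ arbitrary, is therefore a convex set \cite{DW}.

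Any solution $g$ belongs to an associated family $g_\theta$, obtained by rotating the second fundamental form. The maps $g_\theta$ solve (\ref{minimal}) on the universal cover $\wM$. They are equivariant under orthogonal representations of $\Gamma=\pi_1(M)$, which we call their holonomies.

We shall consider the following problem: given $g$, find all minimal surfaces in spheres which are isometric to it. In Euclidean space this was solved by Calabi \cite{Calabi2}. There every minimal surface isometric to $g$ is, up to a translation, a sum of linear images of $g$ and its conjugate. Calabi's argument depends on the Gauss map being holomorphic, and in spheres the problem has been solved only for special $g$ (see \cite{TV, Tsouri} for its history).

Minimal two--spheres, and more generally isotropic surfaces, are rigid \cite{Calabi1, Barbosa, BW}. The surfaces of constant curvature were found by Kenmotsu \cite{Kenmotsu} and Bryant \cite{Bryant}. For $g$ in $S^3$, Ramanathan \cite{Ramanathan} proved that a closed surface has finitely many isometric minimal immersions into the same sphere. Lawson \cite{Lawson} conjectured that, in the non--flat case, the only isometric minimal surfaces in larger spheres are direct sums of the $g_\theta$. Sakaki \cite{Sakaki} and Vlachos \cite{Vlachos} studied this conjecture for the exceptional surfaces of Johnson \cite{Johnson}, whose Hopf differentials are all holomorphic. Tsouri and Vlachos \cite{TV, Tsouri} have results of a similar kind for pseudoholomorphic curves in $S^6$.

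In this paper we make no assumption on the genus, the codimension or the Hopf differentials of either surface.

\begin{theo}\label{main}
Let $g:M\to S^{n-1}$ and $f:M\to S^{N-1}$ be isometric minimal immersions of the same closed surface. Then there exist angles $\theta_1,\dots,\theta_m$, with $m\leq N$, and linear maps $B_j:\R^n\to\R^N$ such that on $\wM$
\be\label{sum}
f=B_1g_{\theta_1}+\dots+B_mg_{\theta_m}.
\ee
\end{theo}
Conversely, every sum (\ref{sum}) satisfies the first equation in (\ref{minimal}), and the other two are linear conditions on the constant matrices $B_j^TB_k$. The next result shows how little freedom these conditions leave.

\begin{theo}\label{moduli}
Let $g$ be a linearly full isometric minimal immersion of $M$ into a sphere. There is an isometric minimal immersion $e$ of $M$, with orthogonal components $e=e_0\oplus e_1\oplus\dots\oplus e_r$, such that every isometric minimal immersion $f$ of $M$ into a sphere is congruent to
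\[
Ae_0\oplus a_1e_1\oplus\dots\oplus a_re_r,
\]
where $A$ is linear and $a_j\geq0$. The numbers $a_j$ determine $f$ up to congruence. Moreover
\begin{enumerate}
\item If the holonomy of some $g_\theta$ fixes no non--zero vector, then $e_0$ is absent and the moduli space is a convex polytope. Thus every $f$ is congruent to a direct sum of immersions from a finite list.
\item If the holonomy of some $g_\theta$ is irreducible over $\C$, then every $f$ is congruent to a direct sum of members of the associated family of $g$.
\end{enumerate}
\end{theo}

Our set--up has a parallel in the work of Dunajski and Plansangkate \cite{DP} on affine spheres. They identify the structure equations with the Lax pair of a Hitchin system whose Higgs field obeys $Q^2=0$, so that the metric is the gauge invariant $\mbox{Tr}(QQ^*)$. They relate this system to a Toda chain, and observe that one scalar equation may come from gauge inequivalent Hitchin systems. We shall see that minimal surfaces in spheres of every dimension admit the same gauge. Isometric surfaces then become Hitchin systems, possibly of different ranks, with a common Toda chain. Each of them defines a symmetry of the linear problem of that chain, and the main step is to prove that on a closed surface these symmetries commute.

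In \cite{DP} a rotational symmetry leads to an isomonodromy problem and to Painlev\'e III. The analogous reduction shows that Theorem \ref{main}, unlike Calabi's theorem, is a global result.

\begin{prop}\label{local}
There exist two isometric minimal immersions $f,g$ of a non--compact simply connected surface into $S^7$ such that $f$ is not of the form {\em(\ref{sum})} for any $m$.
\end{prop}

Section 2 sets up the Hitchin system and section 3 the Toda chain. In section 4 we average over the spectral parameter and prove the commutativity. Theorem \ref{main} is deduced in section 5, and Theorem \ref{moduli} in section 6. The last section contains the proof of Proposition \ref{local}.

\section{Minimal surfaces and the Hitchin equations}
We write $\p=\p_z$, $\pb=\p_{\zb}$, and use $*$ for the conjugate transpose. By a {\em solution} we mean a scalar or vector valued function on $\wM$ such that
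\be\label{linear}
h_{z\zb}+Vh=0.
\ee
A solution $F:\wM\to\C^n$ is {\em admissible} if
\[
F^*F=1,\qquad F^*dF=0,\qquad F\circ\gamma=\rho(\gamma)F\quad(\gamma\in\Gamma)
\]
for a unitary representation $\rho$. The maps (\ref{minimal}) are admissible. Differentiating $F^*F_z=F^*F_{\zb}=0$ gives $|F_z|^2=|F_{\zb}|^2=V$. Thus $F$ is a harmonic map into a sphere, and $V$ and all solutions are real analytic. Let $W(F)$ be the complex span of the components of $F$. We call $F$ {\em full} if $\dim W(F)=n$.

Given an admissible $F$, set $Q=F_zF^*$. Then
\be\label{higgs}
Q^2=0,\qquad \mbox{Tr}(QQ^*)=V,\qquad \pb Q=F_z(F_z)^*-VFF^*=[Q,Q^*]=\p Q^*.
\ee
In terms of $D=d-Qdz+Q^*d\zb$ this gives $D_{\zb}Q=0$ and $[D_z,D_{\zb}]=[Q,Q^*]$. These are the Hitchin equations, in the real form appropriate to harmonic maps \cite{Hitchin, Uhlenbeck}, and $Q$ obeys the first condition of Theorem 1.1 in \cite{DP}. By (\ref{higgs}) the Lax system
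\be\label{lax}
\Phi_\la^{-1}d\Phi_\la=\alpha_\la:=(\la-1)Q\,dz+(1-\la^{-1})Q^*d\zb
\ee
is compatible for all $\la\in\C^*$. We take $\Phi_\la=1$ at a base point. Then $\Phi_\la$ is analytic in $(x,\la)$, and unitary if $|\la|=1$. For $|\la|=1$ define
\[
F^\la=\Phi_\la F.
\]

\begin{lemma}\label{family}
The map $F^\la$ is admissible, and its holonomy $\rho_\la$ is analytic in $\la$. If $F$ is full, so is $F^\la$. For $k\geq1$ the function $(F^\la)^*\p^kF^\la$ is a polynomial in $\la$, the function $(F^\la)^*\pb^kF^\la$ is a polynomial in $\la^{-1}$, and neither has a constant term.
\end{lemma}
{\bf Proof.} We have $QF=F_z$ and $Q^*F=QF_{\zb}=0$, so
\[
\p F^\la=\la\Phi_\la F_z,\qquad \pb F^\la=\Phi_\la F_{\zb},\qquad \p\pb F^\la=-VF^\la.
\]
The matrix $\rho_\la(\gamma)=\Phi_\la(\gamma x)\rho(\gamma)\Phi_\la(x)^{-1}$ does not depend on $x$, and the first claim follows. If $w^*F^\la=0$ for a constant vector $w$, then $a=\Phi_\la^{-1}w$ is orthogonal to $F$ and $F_z$. Hence $da=-\alpha_\la a=0$, and $a=0$ if $F$ is full.

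The two functions in the last claim are
\[
F^*\big(\p+(\la-1)Q\big)^kF,\qquad F^*\big(\pb+(1-\la^{-1})Q^*\big)^kF.
\]
Their constant terms vanish, because $(\p-Q)F=0$ and $F^*(\pb+Q^*)a=\pb(F^*a)$ for any vector function $a$.
\koniec

Suppose that $F$ is real and $\la=\zeta^2$, where $\zeta=e^{i\theta}$. The frame $\widetilde\Phi=\Phi_\la\big(FF^T+\zeta(1-FF^T)\big)$ satisfies $\widetilde\Phi F=F^\la$ and
\be\label{realfamily}
\widetilde\Phi^{-1}d\widetilde\Phi=(\zeta-1)(F_zF^T-FF_z^T)\,dz+\mbox{complex conjugate}.
\ee
This is the usual equation for the associated family. Therefore $F^\la$ is the real map $F_\theta$ up to a constant unitary transformation.

The components of $F^\la$ can be recognised as follows.
\begin{lemma}\label{recognise}
Let $F$ be admissible and let $h$ be a scalar solution. Suppose that a vector function $a$ satisfies
\[
da=F_z\,\bar h\,dz+F\,\overline{h_z}\,d\zb,\qquad a^*F=sh,
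\]
where $s$ is a constant with $\mbox{\em Re}\,s=1/2$. Then $h\in W(F^\la)$ for $\la=-s/\bar s$.
\end{lemma}
{\bf Proof.} Applying $\pb$ to $F^*a=\bar s\bar h$ gives $(F_z)^*a=(\bar s-1)\overline{h_z}$. Hence $\p a=Qa/\bar s$ and $\pb a=Q^*a/(\bar s-1)$. As $\la=(\bar s-1)/\bar s$, this reads $da=-\alpha_\la a$. Thus $w=\Phi_\la a$ is constant, and $sh=w^*F^\la$.
\koniec

\section{The Toda chain}
Fix a coordinate disc in $\wM$, and let $\FF$ be the field of quotients of complex valued real analytic functions on it. Starting from $H_0=1$ and $H_1=V$, define $H_j\in\FF$ by the two dimensional Toda equations
\be\label{toda}
\p\pb\log H_j=V_{j+1}-V_j,\qquad V_j:=H_j/H_{j-1}.
\ee
The chain {\em terminates} if $V_{m+1}=0$ for some $m\geq1$. Otherwise $H_j$ is defined for all $j\in\Z$, and $H_{-j}=1/H_j$.

A solution $h=h_0$ generates a sequence $h_j$ with
\be\label{sequence}
\p h_j=h_{j+1}+(\p\log H_j)h_j,\qquad \pb h_j=-V_jh_{j-1}.
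\ee
The first relation defines $h_j$ for $j>0$, and the second for $j<0$. Both then hold throughout the chain, by induction from (\ref{linear}) and (\ref{toda}). For an admissible map this is the harmonic sequence \cite{BW}.

Let $F$ be admissible and let $P$ be a constant Hermitian matrix. By (\ref{sequence}) the Gram matrix
\[
K^P_{ij}=F_j^*PF_i/H_j
\]
satisfies the equations
\begin{subequations}\label{killing}
\begin{align}
\p Y_{ij}&=Y_{i+1,j}-Y_{i,j-1}+Y_{ij}\,\p\log(H_i/H_j),\label{killa}\\
\pb Y_{ij}&=V_{j+1}Y_{i,j+1}-V_iY_{i-1,j}.\label{killb}
\end{align}
\end{subequations}
Their right hand sides are the commutators of the two coefficient matrices in (\ref{sequence}) with $Y$. A matrix over $\FF$ which obeys (\ref{killing}) will be called a {\em Killing field}. Its $d$th diagonal consists of the entries with $i-j=d$.

\begin{lemma}\label{gram}
Suppose that $F^*PdF=0$, so that $c=F^*PF$ is constant. Then $K^P_{jj}=c$ and $K^P_{j+1,j}=K^P_{j,j+1}=0$ for all $j$. In particular $H_j=|F_j|^2$.
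\end{lemma}
{\bf Proof.} We have $K^P_{00}=c$ and $K^P_{10}=0$. Now use
\[
\p K^P_{jj}=K^P_{j+1,j}-K^P_{j,j-1},\qquad \pb K^P_{j+1,j}=V_{j+1}(K^P_{j+1,j+1}-K^P_{jj})
\]
inductively in both directions, together with the Hermitian symmetry.
\koniec

A terminating chain corresponds to an isotropic surface. The rigidity in this case is known \cite{BW}, and the proof is short.
\begin{lemma}\label{isotropic}
If the chain terminates, then all admissible maps have the same kernel $F(y)^*F(x)$.
\end{lemma}
{\bf Proof.} Let $V_{m+1}=0$. The previous induction gives $F_m^*F_{m+1}=0$, and applying $\pb$ yields $F_{m+1}=0$. Consider $K=K^1$ in the range $0\leq j<i\leq m+1$. If its $d$th diagonal vanishes, where $1\leq d\leq m$, then (\ref{killa}) gives $K_{d+1,0}=K_{d+2,1}=\dots=K_{m+1,m-d}=0$. Hence $F^*\p^kF=0$ for all $k\geq1$. The same argument for $\bar F$ gives $F^*\pb^kF=0$. Together with (\ref{linear}) this determines the Taylor series of $x\mapsto F(y)^*F(x)$ at $x=y$.
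\koniec

Theorems \ref{main} and \ref{moduli} are thus trivial for a terminating chain. {\em Until the end of section 6 we assume that the chain does not terminate.}

A point of the disc is {\em regular} if every $H_j$ is analytic and non--zero there. Regular points are dense by Baire's theorem. A solution is determined by the values of its sequence at one regular point, as they determine its Taylor series. The same holds for a Killing field whose entries are analytic at that point.

Let $\mathcal A$ be the algebra of Killing fields whose $d$th diagonals vanish for all sufficiently negative $d$. Each entry of a product is a finite sum. The {\em order} of a non--zero $Y\in\mathcal A$ is the least $d$ for which the $d$th diagonal is non--zero. We call $Y$ {\em strictly lower triangular} if $Y_{ij}=0$ for $i\leq j$. Part (iii) below is a version of Schur's theorem on commuting differential operators \cite{Schur}.

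\begin{lemma}\label{algebra}
{\bf(i)} If $Y$ is a Killing field and $Y_{i0}=0$ for $i<d$, then $Y_{ij}=0$ for $i-j<d$.\\
{\bf(ii)} $\mathcal A$ is a division algebra, and the order is additive.\\
{\bf(iii)} The centraliser in $\mathcal A$ of an element of positive order is commutative.
\end{lemma}
{\bf Proof.} (i) Suppose that the claim holds for column $j$. Then (\ref{killa}) gives it for column $j-1$, and (\ref{killb}) gives $Y_{i,j+1}=0$ for $i<j+d$. The remaining entry $Y_{j+d,j+1}$ vanishes by (\ref{killa}) with indices $(j+d-1,j+1)$.

(ii) Let $Y$ have order $d$. Equation (\ref{killa}) on the diagonal $d-1$ shows that all entries of the $d$th diagonal equal one function $q\neq0$, the {\em symbol} of $Y$. Equation (\ref{killb}) gives $\pb q=0$. Symbols multiply, and $Y$ is inverted by a geometric series. The inverse is a Killing field because (\ref{killing}) has the form of a commutator.

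(iii) Let $Z$ have order $d>0$ and symbol $q$. Let $X$ commute with $Z$ and have order $0$ and symbol $c$. The entries $x_j=X_{j+1,j}$ satisfy $x_j-x_{j-1}=\p c$, so
\[
0=[X,Z]_{j+d+1,j}=q(x_{j+d}-x_j)=d\cdot q\,\p c.
\]
Thus $c$ is a constant. The centraliser is a division algebra. Choose in it an element $t$ of least positive order. Any non--zero $X$ in the centraliser has the order of some power $t^k$, and $Xt^{-k}$ has a constant symbol $c$. Then $X-ct^k$ is zero or has higher order. Repeating this step expresses $X$ as a Laurent series in $t$ with constant coefficients, and such series commute.
\koniec

\section{Averaging over the spectral parameter}
For an admissible $F$ let $S_F$ be the strictly lower triangular part of its Gram matrix $K^1$. This section is devoted to the following result.
\begin{prop}\label{commute}
If $F$ and $G$ are admissible, then $S_F$ and $S_G$ are commuting elements of $\mathcal A$.
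\end{prop}

The entries of the Gram matrix of $F^\la$ are Laurent polynomials in $\la$, since the vectors $\Phi_\la^{-1}(F^\la)_j$ are. Write this matrix as
\[
\sum_{k\in\Z}\la^kT_F^{(k)}.
\]
Each $T_F^{(k)}$ is a Killing field. Lemmas \ref{family} and \ref{algebra}(i) show that $T_F^{(0)}=1$, and that $T_F^{(k)}$ is strictly lower triangular for $k>0$. By Hermitian symmetry it is strictly upper triangular for $k<0$. Setting $\la=1$ gives
\be\label{SF}
S_F=\sum_{k>0}T_F^{(k)},
\ee
where the sum is finite in each entry.

Now regard $u(x)=(\la\mapsto F^\la(x))$ as a unit vector in $L^2(S^1,\C^n)$, where the circle has measure one, and let $\HH$ be the closed span of these vectors. Inner products are linear in the first argument. By Lemma \ref{family} the solution
\[
x\longmapsto\langle u(x),u(y)\rangle
\]
equals $1$ at $x=y$, and all its derivatives $\p^k,\pb^k$ vanish there. It is the Riemann function \cite{Vekua} of (\ref{linear}), and {\em does not depend on $F$}. We can therefore identify the spaces $\HH$ coming from different $F$ by matching the vectors $u(x)$. The group $\Gamma$ acts unitarily on $\HH$ by $u(x)\mapsto u(\gamma x)$. In the model given by $F$ this action is multiplication by $\rho_\la(\gamma)$.

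The map $w\mapsto\langle u(\cdot),w\rangle$ embeds $\HH$ in the space of bounded solutions. At a regular point the vectors $u_j$ of the sequence of $u$ are orthogonal and $|u_j|^2=H_j$, because $T_F^{(0)}=1$. They form a basis of $\HH$, because a solution is determined by its sequence. The matrix $\langle{\bf X}u_i,u_j\rangle/H_j$ of a bounded operator $\bf X$ is a Killing field, and passing to matrices reverses products. In particular $T_F^{(k)}$ is the matrix of multiplication by $\la^{-k}$ followed by the projection to $\HH$. This operator lies in the algebra $\mathcal M$ of bounded operators on $\HH$ which commute with $\Gamma$.

The next lemma is where we need $M$ to be closed.
\begin{lemma}\label{PI}
For some $l$, the algebra $\mathcal M$ is $*$--isomorphic to a subalgebra of $L^\infty(S^1,M_l(\C))$, not necessarily containing the unit.
\end{lemma}
{\bf Proof.} As $M$ is compact, the interior gradient estimate gives a constant $C$ such that $|\nabla h|\leq C\sup|h|$ for all bounded solutions on $\wM$. Choose $x_1,\dots,x_m$ so that every point of $\wM$ is within distance $1/(2C)$ of some $\gamma x_a$. A bounded solution vanishing at all these points satisfies $\sup|h|\leq\frac12\sup|h|$, and so is zero. Hence the vectors $u(\gamma x_a)$ span a dense subspace of $\HH$.

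Fix $F$, and let $\mathcal N\subset L^\infty(S^1,M_n(\C))$ be the von Neumann algebra generated by the multiplications by $\rho_\la(\gamma)$. It has a faithful normal finite trace. We have shown that the $\mathcal N$--module $\HH$ is generated by $m$ vectors, so it is an orthogonal sum of at most $m$ cyclic modules.

We use two standard facts \cite[Chapter V]{Takesaki}. Every normal positive functional on $\mathcal N$ is given by a vector in $L^2(\mathcal N)$, and the commutant of $\mathcal N$ on $L^2(\mathcal N)$ is the opposite algebra $\mathcal N^{op}$. By the first, $\HH$ is isomorphic to a submodule of $L^2(\mathcal N)^m$. By the second, $\mathcal M$ is a corner of $M_m(\mathcal N^{op})$. Transposition embeds $\mathcal N^{op}$ in $L^\infty(S^1,M_n(\C))$, so we can take $l=mn$.
\koniec

\noindent{\bf Proof of Proposition \ref{commute}.} Let $\mathcal B\subset\mathcal A$ be the algebra generated by $1$ and the $T_F^{(k)},T_G^{(k)}$ with $k>0$. The Amitsur--Levitzki theorem \cite{AL} states that $l\times l$ matrices satisfy
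\[
\sum_{\pi}\mbox{sgn}(\pi)X_{\pi(1)}\cdots X_{\pi(2l)}=0,
\]
where the sum is over all permutations. By Lemma \ref{PI} this identity holds in $\mathcal M$. It therefore holds for elements of $\mathcal B$ at all regular points, and so holds in $\mathcal B$. By Lemma \ref{algebra}(ii) $\mathcal B$ has no zero divisors.

A theorem of Rowen \cite{Rowen} states that every non--zero ideal of a semiprime ring with a polynomial identity contains a non--zero central element of the ring. Apply it to the ideal of strictly lower triangular elements of $\mathcal B$. Either this ideal is zero and $\mathcal B=\C$, or $\mathcal B$ has a central element of positive order. In both cases $\mathcal B$ is commutative, by Lemma \ref{algebra}(iii). The result follows from (\ref{SF}).
\koniec

\section{Isometric immersions}
We now turn Proposition \ref{commute} into a statement about finite matrices. Identities of this kind are familiar from Liv\v sic's theory of commuting operators with imaginary parts of finite rank \cite{LKMV}.

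Let $E:\wM\to\C^n$ be full and admissible, with Higgs field $Q$. Let $\mathcal P$ be the real vector space of Hermitian matrices $P$ which commute with the holonomy of $E$ and satisfy $E^*PdE=0$. It contains the identity. By (\ref{higgs}) there is a Hermitian matrix function $\Omega$ on $\wM$ such that
\[
d\Omega=Q\,dz+Q^*d\zb.
\]
Let $\Pi_j=E_jE_j^*/H_j$ be the orthogonal projection onto $E_j$, and define
\[
\Omega_0=\Omega,\qquad \Omega_j-\Omega_{j-1}=\Pi_j.
\]

\begin{lemma}\label{identity}
Let $P,P'\in\mathcal P$, and set $c=E^*PE$, $c'=E^*P'E$. Then $\Omega PE$ is a solution with sequence $\Omega_jPE_j$. Moreover there is a constant matrix $C$ such that
\be\label{key}
(P'\Omega P-P\Omega P')E=CE,\qquad C+C^*=cP'-c'P.
\ee
\end{lemma}
{\bf Proof.} Put $Q_j=E_{j+1}E_j^*/H_j$. Equations (\ref{sequence}) give $\p\Pi_j=Q_j-Q_{j-1}$, so $\p\Omega_j=Q_j$ and $\pb\Omega_j=Q_j^*$. By Lemma \ref{gram}
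\[
Q_jPE_j=cE_{j+1}=\Pi_{j+1}PE_{j+1},\qquad Q_j^*PE_j=0=\Pi_jPE_{j-1}.
\]
It follows that $\Omega_jPE_j$ satisfies (\ref{sequence}), which proves the first claim.

Let $S^P$ be the strictly lower triangular part of $K^P$. For small $\epsilon$ the map $(1+\epsilon c)^{-1/2}(1+\epsilon P)^{1/2}E$ is admissible. Thus $S^P$ is a linear combination of matrices $S_F$, and $[S^P,S^{P'}]=0$ by Proposition \ref{commute}.

Set $N_j=P'\Omega_jP-P\Omega_jP'$ and $N=N_0$. These matrices are skew--Hermitian. For $i>k$ we have $\Omega_i-\Omega_k=\sum_{k<j\leq i}\Pi_j$, and separating the term $j=i$ gives
\[
E_k^*(N_i-N_k)E_i=H_k[S^P,S^{P'}]_{ik}+E_k^*(cP'-c'P)E_i=E_k^*(cP'-c'P)E_i.
\]
The outer expressions also agree for $i<k$, by complex conjugation, and both vanish for $i=k$. Now consider
\[
E(y)^*N(x)E(x)+\big(N(y)E(y)\big)^*E(x)-E(y)^*(cP'-c'P)E(x).
\]
This is a finite sum of products of a solution in $x$ and the conjugate of a solution in $y$. We have just shown that its double sequence vanishes when $x=y$ is a regular point. It is therefore identically zero. Choosing $n$ values of $y$ for which the $E(y)$ form a basis gives $NE=CE$ with $C$ constant. Substituting this back gives the formula for $C+C^*$.
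\koniec

\begin{prop}\label{span}
Let $F$ and $G$ be full and admissible, and let $m=\dim W(F)-\dim(W(F)\cap W(G))$. There are $\la_1,\dots,\la_m\in S^1$ such that
\[
W(F)\subset W(G)+W(G^{\la_1})+\dots+W(G^{\la_m}).
\]
If $W(F)\cap W(G)=0$, then $F$ is an orthogonal direct sum of at most $m$ maps $B_jG^{\la_j}$, where each $B_j$ intertwines the holonomies of $G^{\la_j}$ and $F$.
\end{prop}
{\bf Proof.} Let $E=(F\oplus G)/\sqrt2$, regarded as a full map into the span of its image. Then $G=BE$ for a linear map $B$ which intertwines the holonomies, and $P=B^*B$ lies in $\mathcal P$ and has $c=1$. Lemma \ref{identity} with $P'=1$ gives
\be\label{keyone}
[\Omega,P]E=CE,\qquad C+C^*=1-P.
\ee
The space $\ker P=\ker B$ has dimension $m$. The compression $C_0$ of $C$ to $\ker P$ satisfies $C_0+C_0^*=1$. It is therefore normal, and its eigenvalues have real part $1/2$.

Let $v\in\ker P$ be an eigenvector of $C_0$ with eigenvalue $s$. The orthogonal complement of $\ker P$ is the image of $B^*$, so $v^*C=sv^*+b^*B$ for a constant vector $b$. Put
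\[
h=v^*E,\qquad a=B\Omega v-b.
\]
Then $da=G_z\bar h\,dz+G\,\overline{h_z}\,d\zb$. Since $v^*P=0$, equation (\ref{keyone}) gives
\[
a^*G=v^*\Omega PE-b^*G=v^*CE-b^*BE=sh.
\]
By Lemma \ref{recognise}, $h\in W(G^\la)$ with $\la=-s/\bar s$. The space $W(E)\supset W(F)$ is spanned by $W(G)$ and these functions $h$, which proves the first statement.

Let $\rho$ be the holonomy of $E$. We have $\Omega\circ\gamma=\rho(\gamma)\Omega\rho(\gamma)^{-1}+D_\gamma$ with $D_\gamma$ constant, so (\ref{keyone}) implies $[C,\rho(\gamma)]=[D_\gamma,P]\rho(\gamma)$. The compression of the right hand side to $\ker P$ vanishes. Thus the eigenspaces of $C_0$ are invariant under $\rho$.

If $W(F)\cap W(G)=0$, then $\ker P$ is the target space of $F$. The projection of $F$ to each eigenspace is equivariant and has the form $B_jG^{\la_j}$. As $G^{\la_j}$ is full, $B_j$ is an intertwiner.
\koniec

\noindent{\bf Proof of Theorem \ref{main}.} Restrict the targets so that $f$ and $g$ are full, and apply Proposition \ref{span}. If $W(f)\cap W(g)\neq0$ we need $g$ and at most $N-1$ further members of its family. Otherwise the second statement gives at most $N$ members. By (\ref{realfamily}), $W(g^\la)=W(g_\theta)$ for $\la=e^{2i\theta}$. This yields (\ref{sum}) with complex $B_j$, and we take real parts.
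\koniec

\noindent{\bf Remark.} Conformality was not used, and the holonomy was allowed to be non--trivial. Theorem \ref{main} therefore holds for any two equivariant harmonic maps from $\wM$ to spheres with the same nowhere vanishing energy density.

\section{The moduli space}
We first relate the holonomy of the associated family to the action of $\Gamma$ on $\HH$.
\begin{lemma}\label{occurs}
Let $F$ be full and admissible, and let $\sigma$ be a finite dimensional irreducible unitary representation of $\Gamma$. If $\sigma$ occurs in $\HH$, then it occurs in $\rho_\la$ for every $\la\in S^1$. Otherwise it occurs in $\rho_\la$ for only finitely many $\la$.
\end{lemma}
{\bf Proof.} The group $\Gamma$ is finitely generated, so the intertwiners from $\sigma$ to $\rho_\la$ form the kernel of a matrix which is analytic in $\la$. This kernel is non--zero either for all $\la$ or for finitely many. An embedding of $\sigma$ in $\HH\subset L^2(S^1,\C^n)$ is a non--zero $L^2$ family of intertwiners, so it forces the first alternative.

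Conversely, assume the first alternative and choose a measurable family of intertwiners $J_\la$ of norm one. If $\sigma$ does not occur in $\HH$, then the image of $\chi J$ is orthogonal to $\HH$ for every bounded function $\chi(\la)$. Hence $J_\la^*F^\la=0$ for almost all $\la$. This is impossible, as $F^\la$ is full.
\koniec

Keep the notation of section 5, and evaluate all sequences at a fixed regular point $x_0$. Define
\[
L=\Big\{v\in\C^n:\ \sum_{j\in\Z}|\Pi_jv|^2<\infty\Big\}.
\]
If $v\in L$, then the sequence of $h=v^*E$ satisfies $\sum|h_j|^2/H_j<\infty$. Thus $h=\langle u(\cdot),w\rangle$, where $w=\sum\bar h_ju_j/H_j\in\HH$.

\begin{lemma}\label{summable}
If $P,P'\in\mathcal P$, then $L$ is invariant under $P$ and contains the image of $[P,P']$.
\end{lemma}
{\bf Proof.} Subtracting a scalar, we may assume that $E^*PE=0$. By Lemma \ref{identity}, $[\Omega,P]E=CE$ with $C+C^*=-P$. The matrices $X_j=[\Omega_j,P]-C$ satisfy $X_j\Pi_j=0$ and $X_j+X_j^*=P$. Hence $\Pi_jX_j=\Pi_jP$, and
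\[
X_j=(1-\Pi_j)X_j+\Pi_jP,\qquad X_{j-1}=X_j-[\Pi_j,P]=(1-\Pi_j)X_j+P\Pi_j.
\]
Both decompositions are orthogonal for the Hilbert--Schmidt norm, so $X_j$ and $X_{j-1}$ have equal norms. The commutators of $P$ with the positive semi--definite matrices $\Sigma_j=\Omega_j-\Omega_{-j}$, $j\geq0$, are therefore bounded. Diagonalising $\Sigma_j$ shows that the same is true for $(1+\Sigma_j)^{1/2}$, because $\sqrt{1+t}$ is Lipschitz for $t\geq0$. A vector $v$ lies in $L$ precisely when $(1+\Sigma_j)^{1/2}v$ is bounded. Hence $PL\subset L$.

Combining (\ref{key}) for the pairs $(P,P')$, $(P,1)$ and $(P',1)$ shows that $[P,P']\Omega E$ is a constant matrix times $E$. Let $v$ lie in the image of the skew--Hermitian matrix $[P,P']$. Then $v^*\Omega E=b^*E$ for a constant $b$, so $a_j=\Omega_jv-b$ is orthogonal to $E_j$ for all $j$. From $a_{j-1}=a_j-\Pi_jv$ we get
\[
|a_{j-1}|^2=|a_j|^2+|\Pi_jv|^2,\qquad v^*a_{j-1}=v^*a_j-|\Pi_jv|^2.
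\]
The first relation gives $\sum_{j>0}|\Pi_jv|^2\leq|a_0|^2$. The partial sums $\tau=\sum_{-k<j\leq0}|\Pi_jv|^2$ satisfy $|v^*a_0-\tau|^2\leq|v|^2(|a_0|^2+\tau)$ by the Cauchy--Schwarz inequality. They are thus bounded, and $v\in L$.
\koniec

\begin{lemma}\label{vanish}
Suppose that $E$ has trivial holonomy. If the image of $P\in\mathcal P$ lies in $L$, then $P=0$.
\end{lemma}
{\bf Proof.} Write $P=\sum\pm v_av_a^*$ with $v_a\in L$, and $v_a^*E=\langle u(\cdot),w_a\rangle$. The vectors $w_a$ are $\Gamma$--invariant. Hence ${\bf K}=\sum\pm\langle\cdot,w_a\rangle w_a$ is a self--adjoint operator of finite rank in $\mathcal M$, and its matrix is $K^P$. The main diagonal of this matrix is constant and square summable, so it vanishes. Let $\bf S$ be the Hilbert--Schmidt operator with matrix $S^P$ at $x_0$. Then ${\bf S}+{\bf S}^*={\bf K}$. The matrix of $\bf S$ is a Killing field which agrees with $S^P$ at $x_0$, and so equals $S^P$.

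We claim that ${\bf S}\in\mathcal M$. By Lemma \ref{algebra}(i), the matrix of $\bf S$ is strictly lower triangular if and only if $\langle{\bf S}\,\pb^ku,u\rangle=0$ for all $k\geq0$. This condition is independent of the coordinate, and extends to $\wM$ by analyticity. It is therefore shared by $\gamma{\bf S}\gamma^{-1}$ for $\gamma\in\Gamma$. The difference ${\bf S}-\gamma{\bf S}\gamma^{-1}$ is skew--adjoint and strictly lower triangular, so it is zero.

The traces of ${\bf S}^k$, $k\geq2$, vanish. By Lidskii's theorem (the trace is the sum of the eigenvalues) $\bf S$ has spectral radius zero. Its image under the embedding of Lemma \ref{PI} is then nilpotent almost everywhere, so ${\bf S}^l=0$. Lemma \ref{algebra}(ii) gives $S^P=0$. Thus $K^P=0$ and $P=0$.
\koniec

\noindent{\bf Proof of Theorem \ref{moduli}.} Equation (\ref{linear}) has a finite dimensional space of solutions on $M$. Choose a full isometric minimal immersion $e$ of $M$ with $\dim W(e)$ maximal, and take $E=e$. For any $f$, the immersion $(e\oplus f)/\sqrt2$ shows that $W(f)\subset W(e)$. So $f$ is congruent to $P^{1/2}e$, and the moduli space is the set of real symmetric matrices with
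\be\label{spectrahedron}
P\geq0,\qquad e\cdot Pe=1,\qquad e_z\cdot Pe_z=0.
\ee
This set lies in $\mathcal P$. It is compact, as one sees by integrating $e\cdot Pe=1$ over $M$.

Let $R_0$ be the smallest real subspace which is invariant under the matrices (\ref{spectrahedron}) and contains the images of their commutators. On $R_0^\perp$ these matrices commute. Let $R_1,\dots,R_r$ be their common eigenspaces there, and let $e_j$ be the projection of $e$ to $R_j$. This gives the normal form. By Lemma \ref{summable}, $R_0\subset L$. If two matrices (\ref{spectrahedron}) have the same eigenvalues $a_j^2$, then their difference has its image in $R_0$, and vanishes by Lemma \ref{vanish}.

To prove part 1, suppose that $R_0\neq0$. Then $\HH$ contains a non--zero $\Gamma$--invariant vector. By Lemma \ref{occurs} applied to $g$, the holonomy of every $g_\theta$ has a non--zero fixed vector, contrary to the hypothesis. Thus $R_0=0$, and (\ref{spectrahedron}) is a compact affine section of the orthant $\{a_j^2\geq0\}$. This is a polytope, and its vertices give the finite list.

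To prove part 2, let $\rho_\la$ be the holonomy of $g^\la$. It is irreducible precisely when its image spans all matrices, so by analyticity it is irreducible outside a finite set $\Lambda\subset S^1$. We include $1$ in $\Lambda$.

No finite dimensional irreducible $\sigma$ occurs in $\HH$. Otherwise $\rho_\la\cong\sigma$ for $\la\notin\Lambda$, by Lemma \ref{occurs}. The corresponding spaces $W(g^\la)$ would then lie in the span of the components of the $\sigma$--equivariant solutions, which is finite dimensional as $M$ is compact. So would all the functions $\langle u(\cdot),w\rangle$, whereas $\HH$ has an infinite orthogonal basis.

Take $f$ to be full. By Lemma \ref{occurs}, for all but finitely many $\mu$ the holonomy of $f^\mu$ has no irreducible constituent in common with any $\rho_\la$, $\la\in\Lambda$. For such $\mu$ we have $W(f^\mu)\cap W(g)=0$. Proposition \ref{span} then writes $f^\mu$ as an orthogonal sum of at most $\dim W(f)$ non--zero maps $B_jg^{\la_j}$, and necessarily $\la_j\notin\Lambda$. By Schur's lemma $B_j^*B_j$ is a scalar $b_j^2$. Therefore
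\[
f^\mu(y)^*f^\mu(x)=\sum_jb_j^2\;g^{\la_j}(y)^*g^{\la_j}(x),\qquad\sum_jb_j^2=1.
\]
Let $\mu\to1$ along a sequence for which the number of terms is constant and the $b_j,\la_j$ converge. In the limit $f$ has the kernel of a direct sum of maps $g_\theta$.
\koniec

\noindent{\bf Remarks.}
\begin{itemize}
\item Both hypotheses can be tested without integrating the Lax pair. By (\ref{lax}) the derivative of $\rho_\la(\gamma)$ at $\la=1$ is the period of $Q\,dz+Q^*d\zb$. This is a non--zero constant multiple of the flux
\[
\oint_\gamma(g_\nu\,g^T-g\,g_\nu^T)\,ds,
\]
where $g_\nu$ is the conormal derivative. Letting $\la\to1$ shows that part 1 applies if the fluxes have no common null vector, and that part 2 applies if they act irreducibly on $\C^n$.
\item In all cases the moduli space has dimension at most $r-1$. We have not determined whether there is a closed surface for which $e_0$ is present.
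\end{itemize}

\section{Painlev\'e reduction}
The constructions of section 2 make sense on any simply connected surface. As in section 8 of \cite{DP}, we look for a Lax pair on which a rotation of $z$ has the same effect as a rotation of the spectral parameter.

Let $z=re^{it}$. Given $\phi(r)\in\C^3$ and $a(r)\in\R^3$, define the $4\times4$ matrices
\[
\widehat\phi=\left(\begin{array}{cc}0&-\phi^T\\ \phi&0\end{array}\right),\qquad
\widehat a=\left(\begin{array}{cc}0&0\\0&a\times\end{array}\right),
\]
where $a\times$ is the matrix of the vector product. The system
\be\label{radial}
\Psi^{-1}d\Psi=\widehat a\,dt+\zeta\,\widehat\phi\,dz+\zeta^{-1}\widehat{\bar\phi}\,d\zb
\ee
is compatible for all $\zeta$ if
\be\label{ode}
ir\,\phi'=a\times\phi,\qquad a'=2ir\,\phi\times\bar\phi.
\ee
We solve (\ref{ode}) for $r$ in an interval around $1$, with
\[
\phi(1)=(\sqrt2,\,i,\,0),\qquad a(1)=(1,1,0),
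\]
and let $t$ range over $\R$. The quantity $\phi\cdot\phi=1$ is conserved.

Let $\Psi$ be an $SO(4)$ valued solution to (\ref{radial}) with $\zeta=1$, and let $F$ be its first column. Then $F_z=\Psi\,(0,\phi)^T$, and (\ref{ode}) gives
\[
F_{z\zb}+VF=0,\qquad V=|\phi(r)|^2>0,\qquad F_z\cdot F_z=1.
\]
By (\ref{realfamily}) the associated family $F_\theta$ corresponds to $\zeta=e^{i\theta}$ in (\ref{radial}). Thus $F_\theta$ is congruent to $F(r,t+\theta)$.

\vskip5pt
\noindent{\bf Proof of Proposition \ref{local}.} Set
\[
g(r,t)=\frac1{\sqrt2}\Big(F(r,t)\oplus F(r,t+\pi/2)\Big),\qquad f(r,t)=g(r,-t).
\]
The Hopf differentials of the two summands cancel, and $V$ depends only on $r$. Hence $f$ and $g$ both satisfy (\ref{minimal}).

We first find the associated family of $g$. Let $Q$ and $\Phi_\la$ be the Higgs field and the frame of $F$. The map $g$ is unitarily congruent to $(F\oplus\Phi_{-1}F)/\sqrt2$. The gauge transformation $\mbox{diag}(1,\Phi_{-1})$ takes this map to $(F\oplus F)/\sqrt2$, and takes its Lax connection (\ref{lax}) to
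\[
Q\otimes(J-1)\,dz+Q^*\otimes(1-J^{-1})\,d\zb,\qquad
J=\frac12\left(\begin{array}{cc}\la+1&\la-1\\1-\la&-\la-1\end{array}\right).
\]
The constant matrix $J$ has eigenvalues $\pm\mu$, where $\mu^2=\la$. Diagonalising it gives $W(g^\la)\subset W(F^\mu)+W(F^{-\mu})$. A relation (\ref{sum}) would therefore imply
\be\label{false}
F(1,-t)=\sum_jB_jF(1,t+t_j)
\ee
for finitely many constants $t_j$ and matrices $B_j$.

On $r=1$ the frame $\Psi$, continued analytically in $z=e^{it}$, satisfies
\be\label{isomonodromy}
z\frac{d\Psi}{dz}=\Psi\,U(z),\qquad U(z)=z\,\widehat\phi-i\,\widehat a-z^{-1}\widehat{\bar\phi}.
\ee
This system has double poles at $0$ and $\infty$, as do the isomonodromy problems for Painlev\'e III \cite{JM, DP}. Let $\mathcal E$ be the differential module $\C(z)^4$ with derivation $z\,d/dz+U$.

The first basis vector generates $\mathcal E$. Indeed, the tangential components of $F_t$ in the frame $\Psi$ are $-2b$, where $b=(\sqrt2\sin t,\cos t,0)$. If $\nabla=\p_t+a\times$, then at $t=0$ the vectors
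\[
b=(0,1,0),\qquad\nabla b=(\sqrt2,0,1),\qquad\nabla^2b=(1,-2,-2\sqrt2)
\]
are linearly independent, and hence so are $F,F_t,F_{tt},F_{ttt}$. Thus $\mathcal E$ is the quotient of the ring of differential operators over $\C(z)$ by the annihilator of $F(1,t)$. The curves $F(1,t+t_j)$ and $F(1,-t)$ correspond in the same way to the pull--backs $\mathcal E_j$ and $\mathcal E'$ of $\mathcal E$ by $z\mapsto e^{it_j}z$ and $z\mapsto1/z$. By (\ref{false}), an operator which annihilates all $F(1,t+t_j)$ also annihilates $F(1,-t)$. So $\mathcal E'$ is a subquotient of $\bigoplus\mathcal E_j$.

We now use the formal classification at $z=\infty$ \cite[Chapter 3]{PS}. A differential module over $\C((1/z))$ has a canonical regular singular summand, with exponents in $\C/\Z$. The exponents of a subquotient are among those of the module. If $U=zU_1+U_0+O(1/z)$ with $U_1$ semisimple, they are the eigenvalues of $U_0$ compressed to $\ker U_1$ along the image of $U_1$.

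In (\ref{isomonodromy}) the matrix $U_1=\widehat\phi$ is semisimple with eigenvalues $\pm i,0,0$. Its kernel is $\{(0,v):\phi\cdot v=0\}$. The compression of $\widehat a$ to this plane is $(a\cdot\phi)\,\phi\times$, and $\phi\times$ has eigenvalues $\pm i$ there. Hence $\mathcal E$ and all $\mathcal E_j$ have exponents
\[
\pm\,a\cdot\phi=\pm(\sqrt2+i).
\]
The same calculation for $\mathcal E'$ gives $\pm\,a\cdot\bar\phi=\pm(\sqrt2-i)$. These two pairs are disjoint modulo $\Z$, so (\ref{false}) is impossible.
\koniec

\end{document}
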